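\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\title{The strength of generic hugeness principles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\col}{Col}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\ot}{ot}

\newcommand{\p}{\mathcal{P}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbT}{\mathbb{T}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\frc}{\mathfrak{c}}

\begin{document}

\begin{abstract}
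We show that if $2^{\omega_1}=\omega_2$ and $[\omega_6]^{\omega_3}$ carries a normal fine ideal with a proper, strongly $\omega_5$-c.c.\ quotient, then $\omega_2$ is huge in an inner model. We find the exact consistency strength of this hypothesis. We also show that real-valued hugeness of the continuum is equiconsistent with a huge cardinal.
\end{abstract}

\maketitle

\section{Introduction}

The generic large cardinal axioms advocated by Foreman \cite{potent,handbook} assert that some forcing adds an elementary embedding of the universe into a sufficiently closed inner model of the extension. The critical point may be as small as $\omega_1$ or $\omega_2$. Such an axiom is usually proved consistent by collapsing the conventional large cardinal of the same name, and a basic question is whether that large cardinal is really needed. For the strong axioms, the lower bounds supplied by inner model theory fall far short, and the answer can be negative. Mohammadpour and Sargsyan \cite{ms} have obtained, from just a Woodin limit of Woodin cardinals, a model in which dense ideals make $\omega_1$ generically supercompact. We show here that for a natural form of generic hugeness the answer is positive, even when all the cardinals involved lie below $\aleph_\omega$.

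Given cardinals $\kappa<\lambda\leq\theta$ and a poset $\bbP$, call $\kappa$ \emph{$\bbP$-generically $(\lambda,\theta)$-huge} if $\bbP$ forces that there is an elementary $j:V\to M\subseteq V[G]$ with critical point $\kappa$, such that $j(\kappa)=\lambda$ and $M$ is a transitive class with $M^\theta\cap V[G]\subseteq M$. When $\bbP$ is trivial, we simply call $\kappa$ \emph{$(\lambda,\theta)$-huge}. Thus $(\lambda,\lambda)$-hugeness is hugeness with target $\lambda$, and $(\lambda,\lambda^+)$-hugeness lies between hugeness and 2-hugeness. Our main result says that for proper forcing, a generic huge embedding yields a real one as soon as the closure exceeds the chain condition.

\begin{theorem}\label{main}
Suppose $2^{<\kappa}=\kappa$, $\theta\in\{\lambda,\lambda^+\}$, and $\kappa$ is $\bbP$-generically $(\lambda,\theta)$-huge, where $\bbP$ is proper and strongly $\rho$-c.c.\ for some regular uncountable $\rho<\theta$. Then $\kappa$ is $(\lambda,\theta)$-huge in an inner model.
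\end{theorem}

Following Usuba \cite{usubaapprox}, a poset is \emph{strongly $\rho$-c.c.}\ if it is $\rho$-c.c.\ and adds no cofinal branch to any $\rho$-Suslin tree. This holds when its square is $\rho$-c.c., so in particular when it is $\rho$-Knaster. It also holds when the poset is $\nu$-c.c.\ for some $\nu<\rho$.

Theorem \ref{main} does not require $\kappa$ or $\lambda$ to be large in $V$. It therefore gives an exact equiconsistency for a statement about small cardinals. We write $[\theta]^\eta$ for the set of subsets of $\theta$ of order type $\eta$.

\begin{theorem}\label{equi}
The following are equiconsistent over ZFC:
\begin{enumerate}
\item\label{e1} There are $\kappa<\lambda$ such that $\kappa$ is $(\lambda,\lambda^+)$-huge.
\item\label{e2} $2^{\omega_1}=\omega_2$, and there is a normal fine ideal on $[\omega_6]^{\omega_3}$ whose quotient algebra is proper and strongly $\omega_5$-c.c.
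\item\label{e3} $2^{\omega_1}=\omega_2$, and there is a normal fine ideal on $[\omega_6]^{\omega_3}$ whose quotient algebra is forcing-equivalent to a countably closed $\omega_5$-Knaster poset.
\end{enumerate}
Moreover, (\ref{e2}) implies that $\omega_2$ is huge with target $\omega_5$ in an inner model.
\end{theorem}

The case $\theta=\lambda$ of Theorem \ref{main} gives the analogue for huge cardinals of Solovay's theorem \cite{solovayrvm} that real-valued measurability is equiconsistent with measurability. This is Corollary \ref{rv} below.

We know of two earlier ways of reaching huge cardinals from generic embeddings. Foreman \cite{smoke} did so from statements about small cardinals, but his hypotheses of decisiveness and condensation prescribe how the embedding moves certain sets. Fuchino and Usuba \cite{fu}, extending \cite{usubaddg}, showed that a tightly generically hyperhuge cardinal is hyperhuge in the least ground of the universe. Their hypothesis provides a proper class of embeddings with arbitrarily high closure. In Theorem \ref{equi} there is a single ideal, and all that is assumed about it is a chain condition and properness.

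Our starting point is Eskew's proof \cite{eskew} that certain generic hugeness principles are incompatible. There, the approximation property lets the target model $M$ recognize a piece of $V$. We reflect this fact and intersect the resulting submodels, in the manner of \cite{usubaddg,fu}. The difficulty is that $M$ sees too little of $V$ for those arguments to put $j[\theta]$ into the image of the intersection. We recover $j[\theta]$ from a stationary partition, by a device of Solovay \cite{solovaygch}. Viale and Wei\ss\ \cite{vw} used properness for a similar purpose, in a setting where a ground model with an inaccessible cardinal is given in advance. Here that model has to be found.

Theorem \ref{main} is proved in \S\ref{grounds}. In \S\ref{cons} we derive the equiconsistencies and describe the cases that the argument leaves open. We write $j[X]$ for the pointwise image of $X$. For background on generic ultrapowers, see \cite{handbook}.

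\section{Generic huge embeddings and local grounds}\label{grounds}

A poset has the \emph{$\rho$-approximation property} of Hamkins \cite{hamkins} if it forces the following: whenever $X\subseteq a\in V$ and $X\cap z\in V$ for all $z\in V$ of size ${<}\rho$, then $X\in V$. We need one direction of a result from \cite{usubaapprox}, also stated in \cite[\S2]{eskew}.

\begin{theorem}[Usuba]\label{usuba}
If $\rho$ is regular and uncountable, then every strongly $\rho$-c.c.\ poset has the $\rho$-approximation property.
\end{theorem}

Let $\rho<\theta$ be regular uncountable cardinals. Call a set $W$ a \emph{$\rho$-ground at $\theta$} if it satisfies the four conditions below. By $\mathrm{ZFC}^-$ we mean ZFC without Power Set, formulated with Collection and the well-ordering principle.
\begin{itemize}
\item[(G1)] $W$ is a transitive model of $\mathrm{ZFC}^-$, and $\theta^+\subseteq W\subseteq H_{\theta^+}$.
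\item[(G2)] For each $f:\theta\to W$, there is a function $F\in W$ such that $f(\xi)\in F(\xi)$ and $|F(\xi)|<\rho$ for all $\xi<\theta$.
\item[(G3)] If $X\subseteq a\in W$ and $X\cap z\in W$ for all $z\in W$ of size ${<}\rho$, then $X\in W$.
\item[(G4)] $W$ is correct about which ordinals $\beta\leq\theta$ have cofinality $\omega$. If $\beta\leq\theta$ has uncountable cofinality and $S\in W$ is a subset of $\beta$ consisting of ordinals of cofinality $\omega$, then $W$ is correct about whether $S$ is stationary in $\beta$.
\end{itemize}
A \emph{ground at $\theta$} is a $\rho$-ground at $\theta$ for some such $\rho$. These conditions persist when $\rho$ is increased, and whether $W$ satisfies them depends only on $W$ and $H_{\theta^+}$.

A \emph{slalom} is a function with domain $\theta$ whose values are subsets of $\theta^+$ of size ${<}\rho$. We say that $F'$ \emph{dominates} $F$ if $F(\xi)\subseteq F'(\xi)$ for all $\xi$. The next lemma is a local relative of Usuba's directedness theorem \cite{usubaddg}. It is important for us that the bound $\rho$ does not go up.

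\begin{lemma}\label{common}
Let $\calW$ be a nonempty family of fewer than $\rho$ many $\rho$-grounds at $\theta$. Then every slalom is dominated by a slalom in $\bigcap\calW$.
\end{lemma}

\begin{proof}
First fix $W\in\calW$. By (G2) and the regularity of $\rho$, each subset of $W$ of size ${<}\rho$ is contained in a member of $W$ of size ${<}\rho$. Likewise, each subset of $W$ of size $\rho$ is contained in a member of $W$ that has size $\rho$ in $W$.

Each slalom $F$ is dominated by a slalom in $W$. To see this, choose $g:\theta\times\rho\to\theta^+$ and $b:\theta\to\rho$ such that $F(\xi)\subseteq\{g(\xi,\zeta):\zeta<b(\xi)\}$ for all $\xi$. Cover them as in (G2) by $g',b'\in W$, with values in $\p(\theta^+)$ and $\p(\rho)$ respectively. Then $\xi\mapsto\bigcup\{g'(\xi,\zeta):\zeta<\sup b'(\xi)\}$ is as desired.

Now let a slalom $F$ be given. By recursion on $\zeta<\rho$, choose for each $W\in\calW$ a set $y^W_\zeta\in W$ of fewer than $\rho$ slaloms such that:
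\begin{itemize}
\item $y^W_{\zeta'}\subseteq y^W_\zeta$ for all $\zeta'<\zeta$;
\item some member of $y^W_\zeta$ dominates $F$ and all members of $y^{W'}_{\zeta'}$, for all $W'\in\calW$ and $\zeta'<\zeta$.
\end{itemize}
This is possible because the pointwise union of fewer than $\rho$ slaloms is a slalom.

Put $Y^W=\bigcup_{\zeta<\rho}y^W_\zeta$. If $z\in W$ has size ${<}\rho$, then $Y^W\cap z=y^W_\zeta\cap z$ for some $\zeta$. So $Y^W\in W$ by (G3), and $W$ contains an enumeration $\la F^W_\zeta:\zeta<\rho\ra$ of $Y^W$.

For all $W,W'\in\calW$, every member of $Y^{W'}$ is dominated by a member of $Y^W$. Since $\rho$ is regular and uncountable, there is $\zeta^*<\rho$ such that the same holds of the initial segments $\{F^{W'}_\zeta:\zeta<\zeta^*\}$ and $\{F^W_\zeta:\zeta<\zeta^*\}$, for all $W,W'$. We may also arrange that these initial segments contain slaloms dominating $F$. Then the slalom $\xi\mapsto\bigcup_{\zeta<\zeta^*}F^W_\zeta(\xi)$ dominates $F$, belongs to $W$, and does not depend on $W$.
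\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $G\subseteq\bbP$ be generic, and let $j:V\to M$ be as hypothesized. Put $\eta=\kappa$ if $\theta=\lambda$, and $\eta=\kappa^+$ if $\theta=\lambda^+$. By the closure of $M$, $\lambda$ is regular in $V[G]$ and $H_{\theta^+}^M=H_{\theta^+}^{V[G]}$. By the chain condition, $V$, $M$ and $V[G]$ agree on $\lambda^+$ and $\theta^+$. Hence $j(\kappa^+)=\lambda^+$, $j(\eta)=\theta$, and $j(\eta^+)=\theta^+$.

The $\rho$-c.c.\ and the $\rho$-approximation property persist when $\rho$ is increased, so we may assume that $\rho=\lambda$ if $\theta=\lambda^+$. We may also assume that $\rho>\kappa$. Indeed, if $\rho\leq\kappa$, then $\kappa$ is a cardinal in $M$, so it is not a successor cardinal in $V$. Then $\lambda$ is a limit cardinal in $M$, and we can replace $\rho$ by $\kappa^+<\lambda$.

In $V$, let $\calG$ be the set of all grounds at $\eta$, and let $U=\bigcap\calG$.

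\begin{claim}\label{visible}
$H_{\theta^+}^V$ is a $\rho$-ground at $\theta$ in $V[G]$, and it belongs to $j(\calG)$.
\end{claim}

\begin{proof}
Condition (G1) is clear, (G2) follows from the chain condition, and (G3) follows from Theorem \ref{usuba}. Condition (G4) holds because proper forcing preserves uncountable cofinalities and stationary sets of ordinals of cofinality $\omega$.

It remains to see that $H_{\theta^+}^V\in M$. By elementarity, $M\models 2^{<\lambda}=\lambda$, so $M\models\theta^{<\lambda}=\theta$. Thus $\p_\rho(\theta)^V$ is a subset of $M$ of size $\theta$, and it belongs to $M$. By the approximation property, $\p(\theta)^V$ is the set of all $X\in\p(\theta)^M$ such that $X\cap z\in\p_\rho(\theta)^V$ for every $z\in\p_\rho(\theta)^V$. So $\p(\theta)^V\in M$, and $H_{\theta^+}^V$ can be decoded from it.
\end{proof}

Using $2^{<\kappa}=\kappa$, choose in $V$ a family $\calG_0\subseteq\calG$ of size at most $\kappa$, such that each bounded subset of $\kappa$ not in $U$ is omitted by some member of $\calG_0$. In $V[G]$, put
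\[
\calW=\{H_{\theta^+}^V\}\cup\{j(W):W\in\calG_0\},\qquad N=\bigcap\calW .
\]
If $\rho'<\eta$ is a cardinal, then $j(\rho')\leq\rho$. So $\calW$ is a family of fewer than $\rho$ many $\rho$-grounds at $\theta$, and Lemma \ref{common} applies to it. We record three properties of $N$.
\begin{itemize}
\item[(N1)] $j(U)\subseteq N\subseteq V$.
\item[(N2)] Every bounded subset of $\kappa$ in $N$ belongs to $U$.
\item[(N3)] If $X\subseteq\theta$ and $X\in N$, then $\p(\theta)\cap L[X]\subseteq N$.
\end{itemize}
Property (N1) holds because $\calW\subseteq j(\calG)$. Property (N2) follows from the choice of $\calG_0$, since $j$ fixes bounded subsets of $\kappa$. For (N3), note that $\p(\theta)\cap L[X]\subseteq L_{\theta^+}[X]\subseteq W$ for each $W\in\calW$.

Let $\gamma=\sup j[\theta]$. Since $j\restriction\theta\in M$ and $j(\theta)>\theta$ is regular in $M$, we have $\gamma<j(\theta)$.

\begin{claim}\label{solovay}
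There is a sequence $\vec x=\la x_\beta:\beta<\theta\ra\in N$ of subsets of $\theta$ such that $j(\vec x)_\gamma=j[\theta]$.
\end{claim}

\begin{proof}
Work in $V[G]$, and let $E=\{\beta<\theta:\cf(\beta)=\omega\}$. By Lemma \ref{common}, there is a slalom $F\in N$ such that $F(\beta)\cap\beta$ is cofinal in $\beta$ for all $\beta\in E$. For $\zeta<\rho$ and $\beta\in E$, let $g_\zeta(\beta)$ be the $\zeta^{\mathrm{th}}$ element of $F(\beta)\cap\beta$, if there is one.

For each $\alpha<\theta$, every $\beta\in E$ above $\alpha$ satisfies $g_\zeta(\beta)\geq\alpha$ for some $\zeta$. Since $\rho<\theta$, Fodor's lemma gives $\zeta<\rho$ and $\alpha'\geq\alpha$ such that $g_\zeta^{-1}\{\alpha'\}$ is stationary. A single $\zeta$ works for unboundedly many $\alpha$. For this $\zeta$, let $\vec T=\la T_\xi:\xi<\theta\ra$ list the stationary fibers of $g_\zeta$ in the order of their values. For $\beta<\theta$ of uncountable cofinality, put
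\[
x_\beta=\{\xi<\theta:T_\xi\cap\beta\text{ is stationary in }\beta\},
\]
and put $x_\beta=\emptyset$ otherwise.

By (G4), every member of $\calW$ computes $\vec T$ and $\vec x$ correctly from $F$ and $\zeta$. So $\vec T,\vec x\in N$, and the displayed definition is also valid in $V$. By elementarity, $j(\vec x)_\gamma$ is the set of $\alpha<j(\theta)$ such that $j(\vec T)_\alpha\cap\gamma$ is stationary in $M$.

The function $e(\beta)=\sup j[\beta]$ belongs to $M$, and it maps the limit ordinals below $\theta$ continuously and increasingly onto a club $D\subseteq\gamma$. Each $\beta\in E$ has cofinality $\omega$ in $V$, so $e(\beta)=j(\beta)$. Thus $j(\vec T)_{j(\xi)}$ contains the stationary set $e[T_\xi]$ for each $\xi<\theta$.

Conversely, suppose $j(\vec T)_\alpha\cap\gamma$ is stationary in $M$, and let $e(\beta)\in D\cap j(\vec T)_\alpha$ with $\beta$ a limit ordinal. Then $e(\beta)$ has cofinality $\omega$, so $\beta\in E$ and $e(\beta)=j(\beta)$. By elementarity, $\beta\in T_\xi$ for some $\xi$. The members of $j(\vec T)$ are pairwise disjoint, so $\alpha=j(\xi)$.
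\end{proof}

It follows that for every $X\subseteq\theta$ in $V$,
\begin{equation}\label{up}
\text{if }\vec x\in L[X],\text{ then }j\restriction\theta\in L[j(X)]\text{ and }L[X]\subseteq L[j(X)].
\end{equation}
The inclusion holds because $X=\{\xi<\theta:j(\xi)\in j(X)\}$.

\begin{claim}\label{correct}
There is $A\subseteq\theta$ in $N$ such that $\vec x\in L[A]$ and $L[A]$ computes $\kappa^+$ and $\eta^+$ correctly.
\end{claim}

\begin{proof}
Let $\sigma\in\{\kappa,\eta\}$, and let $\gamma_\sigma=\sup j[\sigma^+]$. Since $\sigma^+\leq j(\sigma)$ and $j(\sigma^+)=j(\sigma)^+$ is regular in $V[G]$, we have $\gamma_\sigma<j(\sigma)^+$. By Lemma \ref{common}, there is a slalom $F\in N$ with $\gamma_\sigma\subseteq\bigcup_{\xi<j(\sigma)}F(\xi)$. Send each $\alpha<\gamma_\sigma$ to the lexicographically least pair $(\xi,\zeta)$ such that $\alpha$ is the $\zeta^{\mathrm{th}}$ element of $F(\xi)$. This injects $\gamma_\sigma$ into $j(\sigma)\times\rho$, and every member of $\calW$ can carry out the construction. So $N$ contains a well-ordering $w_\sigma$ of a subset of $j(\sigma)$ with order type $\gamma_\sigma$.

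Let $A\in N$ code $\vec x$, $w_\kappa$ and $w_\eta$. Suppose $\tau=(\sigma^+)^{L[A]}<\sigma^+$. Then $j(\tau)$ is a cardinal of $L[j(A)]$ strictly between $j(\sigma)$ and $\gamma_\sigma$. This is impossible, since $w_\sigma\in L[j(A)]$ by (\ref{up}).
\end{proof}

The next claim will let us apply $j$ a second time.

\begin{claim}\label{key}
If $X\subseteq\theta$, $X\in N$, and $A\in L[X]$, then $\p(\theta)\cap L[j(X)]\subseteq N$.
\end{claim}

\begin{proof}
By (N1) and elementarity, it suffices to show that $\p(\eta)\cap L[X]\subseteq U$. Work in $V$. Let $Y\subseteq\eta$ be in $L[X]$, and let $W\in\calG$. By (G3), it is enough to show that $Y\cap z\in W$ for each $z\subseteq\eta$ in $W$ of size ${<}\kappa$.

Choose a nonzero $\beta<\eta$ with $z\subseteq\beta$. By (G2) and Claim \ref{correct}, there are surjections $h\in W$ and $h'\in L[X]$ from $\kappa$ onto $\beta$. For club-many $\alpha<\kappa$, we have $z\subseteq h[\alpha]=h'[\alpha]$. Thus $z$ is contained in some $y\in W\cap L[X]$ with $y\subseteq\beta$ and $|y|<\kappa$. The image of $Y\cap y$ under the transitive collapse of $y$ is a bounded subset of $\kappa$ in $L[X]$. By (N3) and (N2), it belongs to $W$. Hence $Y\cap y\in W$, and so $Y\cap z\in W$.
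\end{proof}

\begin{claim}\label{fixed}
There is $B\subseteq\theta$ in $N$ such that the models $K=L[B]$ and $K^*=L[j(B)]$ have the following properties:
\begin{enumerate}
\item $A\in K\subseteq K^*$, $j\restriction\theta\in K^*$, and $\p(\theta)^{K^*}\subseteq N$.
\item $\lambda$ is inaccessible in $K$, and $\eta^+<\lambda$.
\item $V_\lambda^K=V_\lambda^{K^*}$.
\end{enumerate}
\end{claim}

\begin{proof}
We first show that $\kappa$ is inaccessible in $L[A]$. Otherwise, $L[A]$ contains a one-to-one sequence $\vec s=\la s_\xi:\xi<\kappa\ra$ of subsets of some $\alpha<\kappa$. By Claim \ref{key}, the set $s=j(\vec s)_\kappa\subseteq\alpha$ is in $V$. Since $j(s)=s$, elementarity gives $\xi<\kappa$ with $s=s_\xi$. Then $j(\vec s)_\xi=j(\vec s)_\kappa$, a contradiction.

It follows that $j$ fixes $V_\alpha^{L[A]}$ for all $\alpha<\kappa$, so $V_\kappa^{L[j(A)]}=V_\kappa^{L[A]}$. Also, $\lambda$ is inaccessible in $L[j(A)]$.

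Let $a\subseteq\kappa$ in $L[A]$ be such that $V_\kappa^{L[A]}\subseteq L[a]$. By Claim \ref{key}, $j(a)\in N$. Let $B\in N$ be the join of $A$ and $j(a)$. Then (1) follows from (\ref{up}) and Claim \ref{key}.

Both $A$ and $j(a)$ belong to $L[j(A)]$, so $L[A]\subseteq K\subseteq L[j(A)]$. Hence $\lambda$ is inaccessible in $K$. As $K$ computes $\kappa^+$ and $\eta^+$ correctly, we get (2).

The same inclusions give $V_\kappa^K=V_\kappa^{L[A]}$, and applying $j$ gives $V_\lambda^{K^*}=V_\lambda^{L[j(A)]}$. Finally, $V_\lambda^{L[j(A)]}\subseteq L[j(a)]\subseteq K$, which proves (3).
\end{proof}

Since $\p(\theta)^{K^*}\subseteq V$, we may define
\[
\mu=\{C\in\p(\theta)^{K^*}:\gamma\in j(C)\}.
\]

\begin{claim}\label{amenable}
Suppose that in $V[G]$, $\calY\subseteq\p(\theta)^{K^*}$ and $|\calY|\leq\theta$. Then there is $\calZ\in K^*$ such that $\calY\subseteq\calZ\subseteq\p(\theta)$, $\calZ$ has size at most $\theta$ in $K^*$, and $\mu\cap\calZ\in K^*$.
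\end{claim}

\begin{proof}
Let $\alpha=(2^\eta)^K<\lambda$. We begin with two facts about subsets of $\alpha$ in $V$.

First, every $y\subseteq\alpha$ of size ${<}\kappa$ is contained in some $z\subseteq\alpha$ in $K$ of size ${<}\kappa$. This follows by elementarity, because $j(y)=j[y]\subseteq j[\alpha]$, and $j[\alpha]$ is a member of $K^*$ of size ${<}\lambda$.

Second, if $Y\subseteq\alpha$ and $Y\cap z\in K$ for all $z\in K$ of size ${<}\kappa$, then $Y\in K$. For by elementarity, $j(Y)\cap j[\alpha]\in K^*$, so $Y\in V_\lambda^{K^*}\subseteq K$.

Now let $Y=\{\beta_i:i<\kappa\}\subseteq\alpha$. By the first fact, there is an increasing sequence $\la z_i:i<\kappa\ra$ of subsets of $\alpha$ in $K$, each of size ${<}\kappa$, with $\beta_i\in z_i$. By the second fact, its union belongs to $K$. So subsets of $\alpha$ of size $\kappa$ are covered by members of $K$ of size $\kappa$. Repeating the argument with a sequence of length $\kappa^+$ gives the same for size $\kappa^+$. Since $K$ computes $\eta^+$ correctly, every subset of $\p(\eta)^K$ of size at most $\eta$ is contained in a subset of $\p(\eta)^K$ that belongs to $K$ and has size at most $\eta$ there.

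We have $\calY\in M$. So by elementarity, there is a sequence $\vec C=\la C_\xi:\xi<\theta\ra\in K^*$ of subsets of $\theta$ whose range $\calZ$ contains $\calY$.

Let $X\subseteq\theta$ in $K^*$ code $B$ and $\vec C$. Then $X\in V$ and $K\subseteq L[X]\subseteq K^*$. By Claim \ref{fixed}, $\p(\eta)^{L[X]}=\p(\eta)^K$. Applying $j$, we get $\p(\theta)^{L[j(X)]}=\p(\theta)^{K^*}$. By (\ref{up}), the set
\[
\{\xi<\theta:C_\xi\in\mu\}=\{\xi<\theta:\gamma\in j(\vec C)_{j(\xi)}\}
\]
belongs to $L[j(X)]$, and hence to $K^*$. Thus $\mu\cap\calZ\in K^*$.
\end{proof}

We can now finish the proof. We first check that $\mu\in V$. Let $y\in V$ have size ${<}\rho$, and apply Claim \ref{amenable} to $\calY=y\cap\p(\theta)^{K^*}$. The set $\mu\cap\calZ$ is coded by a subset of $\theta$ in $K^*$, so it is in $V$. Hence $\mu\cap y=\mu\cap\calZ\cap y\in V$, and the approximation property gives $\mu\in V$.

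Our inner model is $L[B,\mu]$. We show by induction on $\xi<\theta^+$ that $\p(\theta)\cap L_\xi[B,\mu]\subseteq K^*$. Limit stages are trivial. Given the statement for $\xi$, apply Claim \ref{amenable} to $\calY=\p(\theta)\cap L_\xi[B,\mu]$. The predicates $\mu$ and $\mu\cap\calZ$ agree on $L_\xi[B,\mu]$, so
\[
L_{\xi+1}[B,\mu]=L_{\xi+1}[B,\mu\cap\calZ]\in K^*.
\]
By the usual condensation argument, every subset of $\theta$ in $L[B,\mu]$ appears before stage $\theta^+$. Therefore $\mu$ measures all of them.

In $L[B,\mu]$, let $\calU$ be the set of all $S\subseteq\p(\theta)$ such that $\{\beta:x_\beta\in S\}\in\mu$. For $S\subseteq\p(\theta)$ in $L[B,\mu]$, Claim \ref{solovay} shows that $S\in\calU$ if and only if $j[\theta]\in j(S)$. So in $L[B,\mu]$, $\calU$ is a $\kappa$-complete normal fine ultrafilter on $\p(\theta)$ that concentrates on $\{x:\ot(x\cap\lambda)=\kappa\}$. Its ultrapower is closed under $\theta$-sequences, and the associated embedding has critical point $\kappa$ and sends $\kappa$ to $\lambda$.
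\end{proof}

\begin{remark}\label{gap}
When $\theta=\lambda^+$, Claim \ref{fixed} shows that $\lambda\geq\kappa^{+3}$. Properness forces $\kappa\geq\omega_2$. So $\omega_2,\omega_5,\omega_6$ are the least values of $\kappa,\lambda,\lambda^+$ at which the hypothesis of Theorem \ref{main} can hold with $\theta=\lambda^+$.
\end{remark}

\section{On the consistency of the ideals}\label{cons}

We will use the following standard fact \cite[\S2]{handbook}. If $I$ is a normal fine $\theta^+$-saturated ideal on a subset of $\p(\theta)$, then its generic ultrapowers are well-founded and closed under $\theta$-sequences in the generic extension, and the identity function represents $j[\theta]$.

\begin{proof}[Proof of Theorem \ref{equi}]
Statement (\ref{e3}) implies (\ref{e2}). Assume (\ref{e2}), and let $j:V\to M$ be a generic ultrapower by the ideal. Then $j(\omega_3)=\ot(j[\omega_6])=\omega_6^V$. By the chain condition and the closure of $M$, the ordinals $\omega_5^V$ and $\omega_6^V$ are consecutive cardinals of $M$, so $j(\omega_2)=\omega_5^V$. Since $\omega_1$ is preserved, the critical point is $\omega_2$. Theorem \ref{main} now shows that $\omega_2^V$ is $(\omega_5^V,\omega_6^V)$-huge in an inner model. This gives the consistency of (\ref{e1}) and the last sentence of the theorem.

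It remains to force (\ref{e3}) from (\ref{e1}). We use Magidor's method \cite{magidor}, with Easton products as in Shioya \cite{shioya}. Let $\kappa$ be $(\lambda,\theta)$-huge, where $\theta=\lambda^+$. Both $\kappa$ and $\lambda$ are Mahlo, and the hypothesis is witnessed by an ultrafilter on $[\theta]^{\kappa^+}$, a set of size $\theta$. Forcing with $\col(\theta^+,2^\theta)$ adds no $\theta$-sequences, so we may assume that $2^\theta=\theta^+$. Let $j:V\to M$ be the ultrapower embedding.

Define posets by recursion on inaccessible $\alpha$, with all indices ranging over inaccessibles:
\begin{itemize}
\item $\bbP_\alpha$ is the Easton-support product of the $\bbR_\beta$ for $\beta<\alpha$.
\item For $\delta<\alpha$, $\bbT_{\delta,\alpha}$ is the set of $\bbP_\delta$-names in $V_\alpha$ for conditions in $\col(\delta^{++},\alpha)$, ordered by forced extension.
\item $\bbR_\alpha=\col(\omega_1,\alpha)\times\prod_{\delta<\alpha}\bbT_{\delta,\alpha}$, with full support.
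\end{itemize}
All of these posets are countably closed. The poset $\bbP_\kappa$ is $\kappa$-c.c., has size $\kappa$, and forces $\kappa=\omega_2=2^{\omega_1}$. We have
\[
j(\bbP_\kappa)=\bbP_\lambda\cong\bbP_\kappa\times\bbT\times\bbS,
\]
where $\bbT$ is the Easton product of the $\bbT_{\kappa,\alpha}$ for $\kappa<\alpha<\lambda$, and $\bbS$ collects the remaining factors.

Let $G\subseteq\bbP_\kappa$ be generic. In $V[G]$, let $\bbQ$ be the Easton product of the $\col(\kappa^{++},\alpha)$ for inaccessible $\alpha\in(\kappa,\lambda)$. It is $\kappa^{++}$-directed-closed and $\lambda$-c.c., and it has size $\lambda$. Let $H\subseteq\bbQ$ be generic. In $V[G][H]$ we have $\kappa=\omega_2=2^{\omega_1}$, $\lambda=\omega_5$, and $\theta=\omega_6$. The set $Z=[\omega_6]^{\omega_3}$ has size $\theta$ there, and $2^\theta=\theta^+$.

Since $|\bbP_\kappa|=\kappa$, the support of each condition in $\bbQ$ is covered by an Easton set in $V$. So, as usual for termspace forcing, coordinatewise evaluation $t\mapsto t^G$ is a projection from $\bbT$ onto $\bbQ$. In $V[G][H]$, put
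\[
\bbR=\{t\in\bbT:t^G\in H\}\times\bbS.
\]
If $g\subseteq\bbR$ is generic, then $G$ and $g$ generate a $\bbP_\lambda$-generic filter $\hat G$, with $V[\hat G]=V[G][H][g]$ and $H\in M[\hat G]$.

The poset $\bbR$ is countably closed. Indeed, a descending $\omega$-sequence $\la t_n:n<\omega\ra$ in its first factor belongs to $V$. Taking names for the coordinatewise unions gives a lower bound $t$ with $t^G=\inf_n t_n^G\in H$.

The poset $\bbR$ is also $\lambda$-Knaster. Let $\la r_\xi:\xi<\lambda\ra$ be a sequence of conditions. The $V$-inaccessibles remain stationary in $\lambda$, and $r_\xi\restriction\xi\in V_\xi$ for each such $\xi$. By Fodor's lemma, there is an unbounded set on which $r_\xi\restriction\xi$ is constant and $r_\xi\in V_{\xi'}$ whenever $\xi<\xi'$. For $\xi,\xi'$ in this set, $r_\xi\cup r_{\xi'}$ is a condition in $\bbT\times\bbS$. Its $\bbT$-part evaluates to the union of two members of $H$, so it is a condition in $\bbR$.

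Now work in $V[\hat G]$, and lift $j$ to $j:V[G]\to M[\hat G]$. The model $M[\hat G]$ is closed under $\theta$-sequences, and $j(\kappa^{++})=\theta^+$. So $j(\bbQ)$ is $\theta^+$-directed-closed, and $j[H]$ has a lower bound $m\in j(\bbQ)$. For each of the $\theta^+$ many functions $f:Z\to\theta$ in $V[G][H]$, fix a $\bbQ$-name $\dot f$ that is forced to be such a function. Build a descending sequence $\la q_\xi:\xi<\theta^+\ra$ below $m$ such that each value $j(\dot f)(j[\theta])$ is decided by some $q_\xi$. Let $\calU$ be the set of $X\in\p(Z)^{V[G][H]}$ whose characteristic function receives the value $1$.

Any $\theta$ many of these decisions are made by a single $q_\xi$. They therefore agree with the values given by a lifting of $j$ to $V[G][H]$, obtained by forcing below $q_\xi$. Hence $\calU$ is a fine ultrafilter on $\p(Z)^{V[G][H]}$, and every choice function on a member of $\calU$ that lies in $V[G][H]$ is constant on a member of $\calU$.

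In $V[G][H]$, let $\dot\calU$ be an $\bbR$-name for such an ultrafilter, and put
\[
I=\{X\subseteq Z:\ \Vdash_\bbR X\notin\dot\calU\}.
\]
This is a normal fine ideal, and $[X]_I\mapsto\|X\in\dot\calU\|$ embeds $\p(Z)/I$ into the Boolean completion of $\bbR$. Given $r\in\bbR$, regard it as a condition in $\bbP_\lambda$, and choose $f\in V$ with $j(f)(j[\theta])=r$. The set $X=\{x\in Z\cap V:f(x)\in G\}$ is forced to be in $\dot\calU$ exactly when $r$ is in the generic filter. So the embedding has dense range, and (\ref{e3}) holds in $V[G][H]$.
\end{proof}

Let $\frc=2^\omega$. Say that $\frc$ is \emph{real-valued huge} if for some cardinal $\lambda>\frc$, there is a $\frc$-additive probability measure defined on all subsets of $[\lambda]^\frc$ whose null ideal is normal and fine.

\begin{corollary}\label{rv}
If $\frc$ is real-valued huge, then $\frc$ is huge in an inner model. The real-valued hugeness of $\frc$ is equiconsistent with the existence of a huge cardinal.
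\end{corollary}

\begin{proof}
Suppose $\frc$ is real-valued huge, as witnessed by a measure on $[\lambda]^\frc$. The quotient by the null ideal is c.c.c., so it is proper and strongly $\omega_2$-c.c. Its generic ultrapowers are closed under $\lambda$-sequences, have critical point $\frc$, and send $\frc$ to $\lambda$. In particular $\omega_2\leq\frc<\lambda$, and $x\cap\frc$ is bounded in $\frc$ for almost all $x$. Pushing the measure forward along $x\mapsto\sup(x\cap\frc)$ shows that $\frc$ is real-valued measurable. By a theorem of Prikry \cite[Theorem 22.2]{jech}, this implies $2^{<\frc}=\frc$. So Theorem \ref{main} applies with $\theta=\lambda$ and $\rho=\omega_2$.

The other direction is Solovay's argument \cite{solovayrvm}. Let $j$ witness that $\kappa$ is huge with target $\lambda$, and add $\kappa$ random reals, making $\frc=\kappa$. Then $j$ lifts in a further extension by a measure algebra. Assign to each $X\subseteq[\lambda]^\kappa$ the measure of the Boolean value $\|j[\lambda]\in j(X)\|$. This assignment is $\kappa$-additive, and its null ideal is normal and fine.
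\end{proof}

Two natural cases lie outside Theorem \ref{main}. The first is $\kappa=\omega_1$, where the forcing cannot be proper. Properness was used only to verify (G4), but (G4) is what places the sequence $\vec x$ in every member of $\calW$. The second is $\rho=\theta=\lambda$, where a slalom on $\lambda$ may have $F(\beta)=\beta$ and so need not yield a stationary partition. Both obstacles arise for the normal fine $\omega_3$-saturated ideal on $[\omega_3]^{\omega_1}$ in Magidor's model \cite{magidor}. We do not know whether the existence of such an ideal implies that there is an inner model with a huge cardinal.

\end{document}
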